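\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\swapnumbers
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\newtheorem*{examples}{Examples}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\HQ}{\mathbb H}\newcommand{\M}{\mathbb M}\newcommand{\B}{\mathbb B}
\newcommand{\ft}{\mathfrak t}\newcommand{\fh}{\mathfrak h}\newcommand{\fk}{\mathfrak k}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}\newcommand{\cM}{\mathcal M}
\newcommand{\SU}{\mathrm{SU}}\newcommand{\Un}{\mathrm U}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\ul}{\underline}

\begin{document}
\title[Selfdual Einstein orbifolds with circle symmetry]{Selfdual Einstein metrics with circle symmetry on compact orbifolds}
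\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a single Killing field forces a compact selfdual Einstein $4$-orbifold of positive scalar curvature to be a finite cover of a quaternion K\"ahler quotient of quaternionic projective space. The same holds for quaternion K\"ahler $4n$-orbifolds with an $n$-torus of isometries. In dimension four we also give a classification by labelled Dynkin diagrams.
\end{abstract}
\maketitle

\section*{Introduction}

A metric on an oriented $4$-orbifold is selfdual Einstein (SDE) if it is Einstein and its antiselfdual Weyl tensor vanishes. This is the case $n=1$ of a quaternion K\"ahler metric in dimension $4n$, and we use the latter term for all $n\geq1$. In positive scalar curvature, the main source of compact examples is the quotient construction of Galicki and Lawson~\cite{GL}. The quotients of quaternionic projective spaces by tori, studied in~\cite{BGMR}, have an $(n+1)$-torus of isometries.

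Calderbank and Singer~\cite{CS} proved the converse for $n=1$: up to orbifold coverings, these quotients exhaust the compact SDE orbifolds of positive scalar curvature with a $2$-torus of isometries. In higher dimensions there are the results of Bielawski~\cite{Bi}, when the associated $3$-Sasakian space is smooth, and of Namikawa~\cite{Na}, who characterizes toric hyperk\"ahler varieties among conical symplectic varieties with a projective symplectic resolution.

All these results assume a torus of the largest possible rank. With one circle fewer there are many examples, but to our knowledge no classification, even for $n=1$. The examples include the orbifolds of Galicki and Nitta~\cite{GN}, Hitchin's $\SO(3)$-invariant orbifold metrics on $S^4$~\cite{Hi}, and the quotients of real Grassmannians in~\cite{BGP,BP}. We show that an $n$-torus suffices, provided that one allows the nonabelian groups occurring in Kronheimer's construction of ALE spaces~\cite{Kr1}.

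Let $\Gamma\subset\SU(2)$ be a finite subgroup containing $-1$, let $R$ be its regular representation, and let $d_1,\dots,d_m$ be the dimensions of its nontrivial irreducible representations. These are indexed by the nodes of a Dynkin diagram of type $A_{2l-1}$, $D$ or $E$. The group
\[
K=\Un(R)^\Gamma/\Un(1)\cong\Un(d_1)\times\dots\times\Un(d_m)\quad\text{acts on}\quad
\M=(\C^2\otimes\operatorname{End}R)^\Gamma\cong\HQ^{|\Gamma|}.
\]
Let $T=\ft/2\pi\Lambda$ be an $n$-torus, and let $v_1,\dots,v_m,u_1,\dots,u_k\in\Lambda$ span $\ft$, the $u_j$ being linearly independent ($0\leq k\leq n$). Viewing lattice vectors as homomorphisms $S^1\to T$, define
\begin{equation}\label{rho}
\rho\colon K\times T^k\to T,\qquad \rho(g,t)=\prod_i v_i(\det g_i)\prod_j u_j(t_j).
\end{equation}
Then $G=\ker\rho$ acts on $\M\oplus\HQ^k$. We write $Q(\Gamma,v,u)$ for the quaternion K\"ahler quotient of $\HQ P^{|\Gamma|+k-1}$ by $G$, i.e., the zero set of the moment map divided by $G$. This generalizes the construction in~\cite{GN}.

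The action on the zero set need not be locally free everywhere. We say that an orbifold is \emph{isometric} to the quotient if the locally free part of the quotient is dense, and there is a homeomorphism between the two spaces which is an isometry over that part.

\begin{result}\label{A}
Let $X$ be a compact connected quaternion K\"ahler $4n$-orbifold of positive scalar curvature, $n\geq1$, and let $T$ be an $n$-torus of isometries of $X$. Then for some finite subgroup $A\subset T$, the orbifold $X/A$ is, after rescaling, equivariantly isometric to one of the quaternion K\"ahler quotients $Q(\Gamma,v,u)$. If $T$ lies in an $(n+1)$-torus of isometries, then $\Gamma$ is cyclic and $G$ is abelian.
\end{result}

In particular, the theorem applies to every compact SDE orbifold of positive scalar curvature with a nonzero Killing field.

\begin{proof}
We give the argument here, quoting propositions which are proved in sections 1--4. Let $C$ be the hyperk\"ahler cone of $X$ and $\mu\colon C\to\ft^*\otimes\R^3$ the moment map of $T$. For $x$ in the complement $B$ of finitely many subspaces of codimension three, $P_x=\mu^{-1}(x)$ is a $T$-orbibundle with connection over a hyperk\"ahler $4$-orbifold $N_x$.

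We first study one level $x_0=(\xi,0,0)\in B$. The orbifold $N_{x_0}$ has a circle action rotating its complex structures. Using this, we show in Proposition~\ref{cone} that it is a crepant partial resolution of $\C^2/\Gamma$ for some $\Gamma\ni-1$. It has finitely many singular points, so the stabilizers of the points of $P_{x_0}$ generate a finite group $A\subset T$. We replace $(X,T)$ by $(X/A,T/A)$.

The degrees of $P_{x_0}$ on the exceptional curves are now lattice vectors $v_i$. The end of $N_{x_0}$ approaches an orbit of zeros of $\mu$, and the isotropy representation there provides the $u_j$ (Lemma~\ref{zeros}). By Proposition~\ref{torelli} these vectors together span $\ft$, so they define a model cone $C'$, the hyperk\"ahler quotient of $\M\oplus\HQ^k$ by $G$. The same proposition identifies the levels of $C$ and $C'$ at $x_0$, as bundles with connection over hyperk\"ahler spaces.

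Next we vary $x$, one component at a time. In either cone, the resulting change of the K\"ahler form of $N_x$ is governed by a potential whose Hessian in $x$ is the inverse Gram matrix of the Killing fields. By the choice of the $u_j$, the two inverse Gram matrices have the same limit at infinity, and the maximum principle shows that the potentials agree. Since $B$ is simply connected, we obtain an isometry between dense open subsets of $C$ and $C'$ (Proposition~\ref{spread}). It extends to an equivariant homeomorphism $C\to C'\smallsetminus\{0\}$ (Proposition~\ref{complete}), and dividing by $\HQ^*$ gives the first assertion.

If $T$ lies in an $(n+1)$-torus, the quotient circle acts triholomorphically on $N_{x_0}$, preserving the radius function of $C$. This action is nontrivial. Otherwise, since there are only finitely many isotropy algebras, a nonzero triholomorphic Killing field would vanish on an open subset of $P_{x_0}$, whose tangent spaces span $TC$ over $\HQ$. We thus get a nontrivial linear triholomorphic circle action on the cone $\C^2/\Gamma$ of Proposition~\ref{cone}. So $\Gamma$ centralizes a circle in $\SU(2)$ and is cyclic, and $K$ is a torus.
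\end{proof}

For $n=1$ we can say exactly which data occur and when they give the same orbifold. Consider pairs $(X,T)$, where $X$ is a compact connected oriented SDE orbifold of positive scalar curvature and $T$ is a circle of isometries. Call two pairs \emph{commensurable} if, after each is divided by a finite subgroup of its circle, they are related by an orientation preserving homothety which carries one circle to the other. The $v_i$ are now integers, and we write $u=u_1$ if $k=1$ and $u=0$ if $k=0$.

\begin{result}\label{B}
The quotients $Q(\Gamma,v,u)$ with $n=1$ are orbifolds, and they give a bijection between the following sets.
\begin{enumerate}
\item[(i)] Commensurability classes of pairs $(X,T)$.
\item[(ii)] Dynkin diagrams of type $A_{2l-1}$, $D$ or $E$, with nodes labelled by integers $v_i\geq0$, together with an integer $u\geq0$ such that $\gcd(v_1,\dots,v_m,u)=1$, taken up to diagram automorphisms.
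\end{enumerate}
The number of nonzero integers among $v_1,\dots,v_m,u$ is $b_2(X)+1$.
\end{result}

\begin{proof}
The quotients are orbifolds by Proposition~\ref{orb}. Every class contains one of them by Theorem~\ref{A}, and $v_i\geq0$ by~\eqref{area} if we take $\xi>0$. The sign of $u$ is immaterial, and multiplying all the labels by $d$ divides the quotient by $\Z_d\subset T$. A diagram automorphism extends to the affine diagram, so it induces an automorphism of $(\M,K)$ in the quiver description~\cite{Kr1}. Thus we have a well-defined surjection from (ii) to (i).

To invert it, we recover the data from $N_{x_0}$. The diagram is the dual graph of the exceptional curves in its minimal resolution. By~\eqref{area}, the images of these curves have areas $2\pi\xi v_i$. By \eqref{level} and~\eqref{limit}, the function $2f-|\nabla f|^2$ on $N_{x_0}$, where $f=r^2/2$, tends to $2\xi u$ at infinity. The ratios of these numbers do not change when $X$ is divided by a finite subgroup of $T$. Nor do they depend on $\xi$ or on the orientation of $T$, since $\HQ^*$ permutes the nonzero levels transitively. Finally, the cone of $Q(\Gamma,v,u)$ is $C'/\{\pm1\}$, and $-1$ acts on $\M\oplus\HQ^k$ as an element of $K\times T^k$, because $-1\in\Gamma$. Its reduced spaces are therefore those of $C'$, and the procedure returns $(\Gamma,v,u)$.

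By Myers' theorem and duality, $b_2(X)+2$ is the Euler characteristic of the underlying space, hence of the fixed set of $T$. We may compute it for $X=Q(\Gamma,v,u)$. The zero set of $\mu$ in $X$ is a point if $u\neq0$ and a circle orbit if $u=0$. Its complement is $P_{x_0}/S^1$, with $S^1\subset\HQ^*$, and the fixed set of $T$ there is homeomorphic to the fixed set of $S^1$ in $P_{x_0}/T$. This has Euler characteristic $\chi(N_{x_0})=1+\#\{i:v_i\neq0\}$.
\end{proof}

\begin{rems}
When $n=1$ and $\Gamma$ is cyclic, a maximal string of $d-1$ zero labels corresponds to a subtorus of $G$ which reduces a summand $\HQ^d$ of $\M$ to $\HQ/\Z_d$. Performing these reductions first leaves an abelian quotient of $\HQ P^{b_2(X)+1}$, as in~\cite{CS}.

Nonabelian groups cannot be avoided in Theorem~\ref{A}. A torus quotient has $n+1$ commuting Killing fields, whereas the Wolf spaces of $G_2$, $\SO(7)$ and $\SO(8)$ are simply connected, with isometry groups of rank $n=2,3,4$ respectively.

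We do not know whether every compact SDE orbifold of positive scalar curvature is, up to coverings, a quotient of some $\HQ P^N$. Theorem~\ref{A} reduces this question to the case in which the universal orbifold cover has finite isometry group, where our method does not apply. For $n\geq2$ we also leave open which $Q(\Gamma,v,u)$ are orbifolds.
\end{rems}

\begin{examples}
Let $n=1$. If all $v_i>0$ then $G$ acts locally freely on the zero set, and for $u=1$ we obtain the orbifolds of~\cite{GN}. The diagram $A_1$ with $v_1=u=1$ gives $\C P^2$. If all $v_i=0$, we obtain a quotient of the round sphere.

If $b_2(X)=0$ and $X$ does not have constant curvature, then $u=0$ and exactly one node $i$ has a nonzero label. Thus each of the nonround metrics in Hitchin's family~\cite{Hi} is a cyclic cover of the quaternion K\"ahler quotient of some $\HQ P^{|\Gamma|-1}$ by $\SU(d_i)\times\prod_{j\neq i}\Un(d_j)$.
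\end{examples}

The remaining sections supply the results used above. Section 1 concerns the moment map on $C$. Section 2 recalls Kronheimer's construction and describes the model. Section 3 compares the two cones at one level, and section 4 at all levels. Section 5 treats the singular points of the four-dimensional quotients.

Several of our tools are borrowed. The passage from $X$ to $N_{x_0}$ is, for $n=1$, the correspondence of Haydys~\cite{Ha}. The potential in section 1 is a Legendre transform as in~\cite{HKLR}, and the limit~\eqref{limit} is the matrix familiar from toric hyperk\"ahler geometry~\cite{Bi}. Moving one component of the level at a time is a device from~\cite{Kr1}, and Proposition~\ref{torelli} is an orbifold analogue of a special case of Kronheimer's Torelli theorem~\cite{Kr2}.

\numberwithin{equation}{section}

\section{Torus actions on hyperk\"ahler cones}

\subsection{The cone and its reductions}\label{setup}

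Let $C$ be the cone, without its vertex, over the $3$-Sasakian $\SO(3)$-orbibundle of $X$~\cite{Sw,BG}. It is a hyperk\"ahler orbifold of dimension $4n+4$, with complex structures $I_a$ and K\"ahler forms $\omega_a=g(I_a\cdot,\cdot)$. Let $r$ be the radius, $f=r^2/2$ and $E=\nabla f$. Then $\nabla E=\mathrm{id}$ and $dd^c_af=2\omega_a$, where $d^c_a\phi=-d\phi\circ I_a$; we write $d^c=d^c_1$. The fields $E$ and $I_aE$ generate an action of $\HQ^*/\{\pm1\}$ with quotient $X$.

The action of $T$ lifts to a triholomorphic action commuting with $\HQ^*$. Writing $\ul v$ for the Killing field of $v\in\ft$, the moment map is
\[
\mu_a(v)=\tfrac12g(I_aE,\ul v),\qquad\nabla\mu_a(v)=-I_a\ul v.
\]
We regard $x\in\ft^*\otimes\R^3$ as a linear map $\ft\to\R^3$. Note that $\mu(p)$ vanishes on the isotropy algebra of $p$. There are finitely many isotropy algebras, all rational. Choose a nonempty finite set $\cV\subset\Lambda\smallsetminus\{0\}$ meeting each nonzero one, and put
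\[
B=\{x:x(v)\neq0\text{ for all }v\in\cV\},\qquad C_B=\mu^{-1}(B).
\]
We are free to enlarge $\cV$ later. The set $B$ is simply connected. It always contains $x_0=(\xi,0,0)$, where we fix $\xi\in\ft^*$ vanishing on no nonzero lattice vector.

Let $C^\circ$ be the set of nonsingular points with trivial stabilizer; the superscript $\circ$ will denote the corresponding part of any subset or quotient. The complement of $C^\circ$ is a locally finite union of proper hyperk\"ahler suborbifolds, and $\mu(v)\colon C\to\R^3$ is a submersion wherever $\ul v\neq0$. Hence the complement of $C^\circ_B$ has codimension at least three.

For $x\in B$, the torus acts locally freely on $P_x=\mu^{-1}(x)$, and $N_x=P_x/T$ is a hyperk\"ahler $4$-orbifold on which $f$ is proper. Its singular points are isolated and its smooth part is $N_x^\circ$. The metric defines a connection $\theta$ on $P_x$, with $d\theta\wedge\omega_a=0$~\cite{GoN}.

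Let $\Phi\in S^2\ft$ be the inverse of the Gram form $g(\ul v,\ul w)$, viewed either as a form on $\ft^*$ or as a map $\ft^*\to\ft$. Along $P_x$, the bundle $TC$ is the orthogonal sum of $\ker\theta$, $\ul\ft$ and the $I_a\ul\ft$. For $\eta\in\ft^*$, the vector field
\[
H_{a,\eta}=-I_a\ul{\Phi\eta}
\]
lifts the constant field $\eta\otimes e_a$ on $B$, and has squared length $\Phi(\eta,\eta)$.

At the level $x_0$, let $Y$ be the gradient of $f$ on $N_{x_0}$, identified with its horizontal lift. Since $E\perp\ul\ft$ and $d\mu(E)=2\mu$, we have (cf.~\cite{Ha})
\begin{equation}\label{level}
E=Y+2H_{1,\xi},\qquad 2f-|Y|^2=4\Phi(\xi,\xi),\qquad\omega_1=\tfrac12dd^cf+\xi(d\theta).
\end{equation}
The last equation is on $N_{x_0}$, and is obtained by differentiating the restriction of $g(I_1E,\cdot)$ to $P_{x_0}$. The field $I_1E$ is tangent to $P_{x_0}$. Hence $I_1Y$ generates a holomorphic isometric circle action on $N_{x_0}$, and $\mathcal L_Y\Omega=2\Omega$ for $\Omega=\omega_2+i\omega_3$.

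\begin{lem}\label{zeros}
The zero set of $\mu$ is a finite union of orbits of $\HQ^*\times T$. For each of them there are linearly independent $u_1,\dots,u_k\in\Lambda$, each spanning an isotropy algebra, such that on an invariant neighbourhood of the orbit
\begin{equation}\label{limit}
\Phi=\sum_{j=1}^k\frac{u_j\otimes u_j}{2|x(u_j)|}+O(1/r)\qquad\text{as }r\to\infty,
\end{equation}
uniformly for $x=\mu$ in compact subsets of $B$. Consequently $\Phi$ is bounded over compact subsets of $B$.
\end{lem}

\begin{proof}
We work in a uniformizing chart about a zero $p$ with $r(p)=1$. Let $\fh$ be its isotropy algebra and $k=\dim\fh$. Since $\mu(p)=0$, the quaternionic spans of $E$ and $\ul\ft$ at $p$ are orthogonal, of quaternionic dimensions $1$ and $n-k$. The algebra $\fh$ acts trivially on both. It therefore acts faithfully on their complement $\nu\cong\HQ^k$, as a Cartan subalgebra of $\mathfrak{sp}(k)$. So $\nu$ is a sum of quaternionic lines $\nu_j$, and $\fh$ has a basis $u_j$ such that $u_j$ acts as a complex structure on $\nu_j$ and trivially on the other lines. As the action is effective, $u_j\in\Lambda$, and $\R u_j$ is the isotropy algebra of a nearby point.

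Let $F$ be the fixed locus of $\fh$; the splitting extends to its normal bundle. At the point $\exp_q(w)$, with $q\in F$ and $w=\sum w_j$ normal to $F$, Taylor expansion gives
\begin{gather*}
|\mu(u_j)|=\tfrac12|w_j|^2+O(|w|^3),\qquad g(\ul u_i,\ul u_j)=\delta_{ij}|w_j|^2+O(|w|^3),\\
g(\ul u_j,\ul v)=O(|w|^2)\quad\text{for } v\in\ft.
\end{gather*}
The last function has no linear term because it is $\fh$-invariant. Thus the zeros of $\mu$ near $p$ lie in $F$. On $F$, the map $\mu$ is a submersion to $(\ft/\fh)^*\otimes\R^3$, so they form a submanifold of dimension $4+n-k$. This is the dimension of the orbit of $p$. The orbits are therefore open in $\mu^{-1}(0)$, and finite in number by compactness.

Now take a point of $P_x$ with $r$ large. Its rescaling to radius one has moment $x/r^2$, so is close to a zero of $\mu$, which we may take to be $p$ after applying an element of $\SO(3)\times T$. Then $|w_j|^2=2|x(u_j)|/r^2+O(r^{-3})$. With respect to $\fh$ and a complement, the Gram matrix at the original point has diagonal blocks $\operatorname{diag}(2|x(u_j)|)+O(1/r)$ and $r^2$ times a uniformly positive matrix. Its off-diagonal blocks are bounded. Inverting it gives~\eqref{limit}.
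\end{proof}

\subsection{Variation of the level}\label{vary}

Fix $a$, and let $e^v$ be the time-one flow of $-I_a\ul v$, which is complete because it commutes with dilations. These flows extend $T$ to an $I_a$-holomorphic action of $T_\C$ preserving $C^\circ$. A trajectory of $H_{a,\eta}$ has the form $e^{v(t)}p$ with $\dot v=\Phi\eta$. By Lemma~\ref{zeros}, it exists over any compact segment in $B$ in the direction $\eta\otimes e_a$, and its length is bounded independently of $p$. Composing such flows shows that $C_B\to B$ is a fibre bundle. Since $C_B$ is connected and $B$ is simply connected, \emph{each $P_x$ is nonempty and connected}.

Use the flow of $H_{a,\eta}$ to pull back the data at the level $x+\eta\otimes e_a$ to $P_x^\circ$, and call the results $\Phi^\eta$, $\theta^\eta$ and $\omega_b^\eta$. Define a function on $N_x^\circ$ by
\[
\ell^\eta=\int_0^1(1-s)\,\Phi^{s\eta}(\eta,\eta)\,ds.
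\]
We claim that, with $\partial$ denoting differentiation in $\eta$,
\begin{equation}\label{var}
\begin{gathered}
\Phi^\eta=\partial^2\ell^\eta,\qquad\theta^\eta=\theta-d^c_a\partial\ell^\eta,\\
\omega_a^\eta=\omega_a+\eta(d\theta)-dd^c_a\ell^\eta,\qquad\omega_b^\eta=\omega_b\quad(b\neq a).
\end{gathered}
\end{equation}
Indeed, $v\mapsto\mu_a(e^vp)$ is the gradient of $\frac12f(e^vp)$, whose Hessian is the Gram form. So the flow takes $p$ to $e^hp$, where $h=h(\eta)$ is the unique solution of $\mu_a(e^hp)=x_a+\eta$. Then $\partial h=\Phi^\eta$ is symmetric, and hence $h=\partial\ell^\eta$.

The set $D=T_\C\cdot P_x^\circ$ is a holomorphic principal bundle over $(N_x^\circ,I_a)$. Define $\sigma\colon D\to\ft$ by $\sigma(e^vp)=v$ for $p\in P_x^\circ$. The connection on $P_x^\circ$ is $d^c_a\sigma$, and that on the level $\{\sigma=h\}$ is $d^c_a(\sigma-h)$. This gives $\theta^\eta$. Finally, on each level, the contraction of $H_{a,\eta}$ with $\omega_b$ restricts to $\delta_{ab}\,\eta(\theta)$. Cartan's formula and integration along the flow give the remaining equations.

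\section{Kronheimer's construction}

\subsection{ALE spaces}\label{facts}

Let $\mu_K$ be the moment map of $K$ on $\M$. For central $\zeta\in\fk^*\otimes\R^3$, put $M_\zeta=\mu_K^{-1}(\zeta)/K$, and let $M_\zeta^\circ$ be the set of free orbits. Let $\varpi_i\in\fk^*$ be the weight of the character $\det g_i$. We use the following facts from \cite{Kr1,KN,CaSl,CB}; see also \cite[\S2]{CW} for nongeneric parameters.

\begin{enumerate}
\item[(K1)] All stabilizers in $K$ are connected. For each $\zeta$, the manifold $M^\circ_\zeta$ is connected and unbounded. Its complement in $M_\zeta$ consists of finitely many Kleinian singular points. The space $M_0$ is the flat cone $\C^2/\Gamma$, and its only nonfree orbit is the origin.
\item[(K2)] Let $\cS$ be the set of zeros of the complex moment map which are stable for $\sum\varpi_i$. It is a principal $K_\C$-bundle over the minimal resolution $S$ of $M_0$. Holomorphic line bundles on $S$ are classified by their degrees on the exceptional curves $\Sigma_1,\dots,\Sigma_m$, and the characters $\det g_i$ give the basis dual to these curves.
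\item[(K3)] Let $\kappa=\sum\kappa_i\varpi_i$ with $\kappa_i\geq0$. Every point of $\cS$ is $\kappa$-semistable, and it is $\kappa$-stable unless it lies over a curve $\Sigma_i$ with $\kappa_i=0$. The space $M_{(\kappa,0,0)}$ is obtained from $S$ by contracting these curves, compatibly with the holomorphic symplectic forms.
\end{enumerate}
Here, as in \cite{KeN,Ki}, the orbit of a $\kappa$-stable point $p$ meets the level $(\kappa,0,0)$ at the points $gp$ for which $g\in K_\C$ minimizes $\frac14|gp|^2-\sum\kappa_i\log|\det g_i|$.

Let $\theta_K$ and $\Phi_K$ be the connection and inverse Gram form for $K$. The curvature of $\theta_K$ is antiselfdual~\cite{GoN}, and~\eqref{level} holds on $M^\circ_{(\kappa,0,0)}$ with $\kappa$ in place of $\xi$, by the same computation. Positivity of areas then fixes the sign in (K2): $\int_{\Sigma_i}\varpi_j(d\theta_K)=2\pi\delta_{ij}$ when all the $\kappa_i$ are positive. Since $K$ acts freely on $\mu_K^{-1}(0)\smallsetminus\{0\}$, rescaling shows that
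\begin{equation}\label{decay}
\Phi_K=O(|p|^{-2})\quad\text{as $|p|\to\infty$ with $\mu_K(p)$ bounded.}
\end{equation}

\begin{lem}\label{bounded}
With $\kappa$ as in \textup{(K3)}, let $p$ range over the $\kappa$-stable points of a compact subset of $\cS$, and let $gp$ lie in the level $(\kappa,0,0)$. Then $|gp|$ is bounded, and so is $L_i=\log|\det g_i|$ for each $i$ with $\kappa_i>0$.
\end{lem}

\begin{proof}
Each point of $\cS$ is $\varpi_i$-semistable, so some polynomial transforming by a positive power of $\det g_i$ is nonzero there. By compactness, $L_i\leq c+c\log(1+|gp|)$ for a constant $c$. The minimizing property gives $\frac14|gp|^2-\sum\kappa_iL_i\leq\frac14|p|^2$. Together these bound $|gp|$, then each $L_i$ from above, and then $\sum\kappa_iL_i$ from below.
\end{proof}

\subsection{The model cone}

Given data as in~\eqref{rho}, put $\hat K=K\times T^k$ and let $C'=\mu_G^{-1}(0)/G$ be the hyperk\"ahler quotient of $\M\oplus\HQ^k$. Thus $Q(\Gamma,v,u)=(C'\smallsetminus\{0\})/\HQ^*$. We mark objects on $C'$ with a prime. The torus $T=\hat K/G$ acts on $C'$ with connected stabilizers, by (K1). Its moment map $\mu'$ takes the value $x$ at the class of $(p,q)$ when
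\[
\mu_K(p)=\lambda x:=\sum_i\varpi_i\otimes x(v_i)
\]
and the $j$th circle has moment $x(u_j)$ at $q_j\in\HQ$, so that $|q_j|^2=2|x(u_j)|$.

Let $C'^\circ$ be the hyperk\"ahler manifold formed by the points where $\hat K$ acts freely. Enlarge $\cV$ so that it meets every nonzero image under $\rho_*$ of an isotropy algebra of $\hat K$ on $\M\oplus\HQ^k$. For $x\in B$ we then have $N_x'^\circ=M^\circ_{\lambda x}$, and $P_x'^\circ$ is the $T$-bundle associated by $\rho$ to Kronheimer's $K$-bundle, with connection $\rho_*\theta_K$.

\begin{lem}\label{model}
The set $C_B'^\circ$ is dense in $C'$. On it, $\Phi'$ is bounded over compact subsets of $B$ and satisfies~\eqref{limit}. The flows of \S\ref{vary} exist on $C_B'^\circ$ and satisfy~\eqref{var}.
\end{lem}

\begin{proof}
Free points are dense in each level of $\mu_K$, the map $\mu_K$ is a submersion at them, and the moment map $\HQ\to\R^3$ is open. This gives density.

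The Gram form of $T$ is the quotient of that of $\hat K$, so
\[
\Phi'=\rho_*\Phi_K+\sum_j\frac{u_j\otimes u_j}{2|x(u_j)|},
\]
and~\eqref{limit} follows from~\eqref{decay}. It remains to bound $\Phi'$ near a point $z\in\M\oplus\HQ^k$ at a level $x\in B$. Let $\mathfrak l$ be its isotropy algebra. Then $x$ vanishes on $\rho_*\mathfrak l$, so $\rho_*\mathfrak l=0$ by the choice of $\cV$. Up to the action of $\hat K$, a nearby point is $z+y$ with $y$ normal to the orbit of $z$. Write $w\in\hat\fk$ as $w_0+w_1$, with $w_0\in\mathfrak l$ and $w_1\perp\mathfrak l$. The vector $w_0\cdot(z+y)=w_0\cdot y$ is also normal to the orbit. Projecting to the tangent space of the orbit gives $|w\cdot(z+y)|\geq c|w_1|\geq c'|\rho_*w|$ for small $y$, with $c,c'>0$. This bounds $\Phi'$.

By the Kempf--Ness theorem~\cite{KeN}, the $G$-free part of $C'$ is, for each $I_a$, the space of closed free $G_\C$-orbits in the zero set of the complex moment map of $G$. So $T_\C=\hat K_\C/G_\C$ acts on it, preserving $C'^\circ$. The construction of the flows and the proof of~\eqref{var} now apply unchanged.
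\end{proof}

\section{Identification of one level}

We shall repeatedly use the following form of the maximum principle.

\begin{lem}\label{max}
Let $N$ be a connected noncompact complex $2$-orbifold, and $N^\circ$ the complement of a closed discrete set containing its singular points. Let $\hat\omega$ be a K\"ahler form on $N^\circ$. Suppose that $\psi\in C^\infty(N^\circ)$ is locally bounded on $N$ and that $\hat\omega\wedge dd^c\psi=0$. If $W\subset N$ is open and relatively compact, with $\partial W\subset N^\circ$, then $\psi$ lies between $\min_{\partial W}\psi$ and $\max_{\partial W}\psi$ on $W\cap N^\circ$.
\end{lem}

\begin{proof}
In a uniformizing ball about a deleted point, $\psi+\varepsilon\log|z|$ is $\hat\omega$-subharmonic and tends to $-\infty$ at the centre. Letting $\varepsilon\to0$, we see that $\psi$ is bounded on the punctured ball by its maximum on the boundary sphere. So the supremum of $\psi$ over $\overline W\cap N^\circ$ is attained, and the strong maximum principle applies. The same holds for $-\psi$.
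\end{proof}

If $\omega$ and $\omega'$ are K\"ahler forms with $\omega^2=\omega'^2$ and $\omega-\omega'=dd^c\psi$, the equation in the lemma holds with $\hat\omega=\omega+\omega'$.

\subsection{The asymptotic cone}

For the rest of this section we write $N=N_{x_0}$, $P=P_{x_0}$ and $\omega=\omega_1$, and use the complex structure $I_1$. Since $|Y|^2\leq2f$ and $f$ is proper, $Y$ has a complete flow $\gamma_t$. Together with $I_1Y$ it generates a holomorphic $\C^*$-action.

\begin{prop}\label{cone}
There are a finite group $\Gamma\subset\SU(2)$ containing $-1$ and a proper holomorphic map $N\to\C^2/\Gamma$, under which $Y$ and $\Omega$ correspond to the Euler field and the standard symplectic form. The orbifold $N$ is obtained from the minimal resolution $S$ by contracting some of the curves $\Sigma_i$. The pullback of $|z|^2/2$ is $f_\infty=\lim_{t\to\infty}e^{-2t}f\circ\gamma_t$.
\end{prop}

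\begin{proof}
By~\eqref{level}, $Yf=2f-b$, where $b=4\Phi(\xi,\xi)$ is bounded. Hence the limit exists uniformly, and
\begin{equation}\label{finf}
f_\infty=f-\int_0^\infty e^{-2s}\,b\circ\gamma_s\,ds.
\end{equation}
This function is continuous, proper, nonnegative and circle invariant, and $f_\infty\circ\gamma_t=e^{2t}f_\infty$. Since $\Omega$ is exact, $N$ is noncompact, so $N_\infty=\{f_\infty>0\}$ is nonempty. The field $Y$ has no zeros on $N_\infty$, so $N_\infty$ contains no singular points.

From $\mathcal L_Y\omega=dd^cf$ we get
\begin{equation}\label{blow}
e^{-2t}\gamma_t^*\omega=e^{-2t}\omega+dd^c\Bigl(e^{-2t}\int_0^tf\circ\gamma_s\,ds\Bigr)\longrightarrow\omega_\infty:=\tfrac12dd^cf_\infty,
\end{equation}
with locally uniform convergence of potentials. Each form on the left has square $\frac12\Omega\wedge\bar\Omega$. The Monge--Amp\`ere operator is continuous under locally uniform convergence of continuous plurisubharmonic functions~\cite{BT}, so $\omega_\infty^2=\frac12\Omega\wedge\bar\Omega$ too.

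On $N_\infty$ choose local holomorphic coordinates $(z,w)$ with $Y=\partial/\partial\operatorname{Re}w$. Then $\Omega=e^{2w}\alpha(z)\,dz\wedge dw$ and $f_\infty=e^{2\operatorname{Re}w+\phi(z)}$, with $\phi$ continuous and subharmonic. By mollifying $\phi$, we see that the Monge--Amp\`ere equation says $\Delta\phi=c|\alpha|^2e^{-2\phi}$ in the sense of distributions, with $c>0$ constant. So $\phi$ is smooth, and $(\omega_\infty,\Omega)$ is a hyperk\"ahler structure on $N_\infty$. It is a cone with Euler field $Y$. Its link is a compact Einstein $3$-manifold, hence has constant curvature. Each component of $N_\infty$ is therefore $(\C^2\smallsetminus\{0\})/\Gamma$ for some $\Gamma\subset\SU(2)$. Since $-1\in\HQ^*$ acts trivially on $C$, we have $-1\in\Gamma$.

Fix a component, and extend the $\Gamma$-invariant polynomials vanishing at the origin by zero to the rest of $N$. The extensions are continuous, and holomorphic where they are nonzero, hence holomorphic by Rad\'o's theorem. As $N$ is connected, the component is dense. We obtain a proper map $N\to\C^2/\Gamma$ which is an isomorphism away from the origin. The singularities of $N$ are Kleinian, so $\Omega$ extends without zeros to its minimal resolution. That surface thus contains no $(-1)$-curves, and it is $S$.
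\end{proof}

In particular $N$ has one end, which approaches a single orbit of zeros of $\mu$. The flows of \S\ref{vary} move points a bounded distance, so the ends of all the $N_x$ approach the same orbit. From now on the $u_j$ are the vectors attached to this orbit, and~\eqref{limit} holds throughout $C_B$.

\subsection{The metric and the connection}

As in the proof of Theorem~\ref{A}, we now divide by a finite subgroup, so that $T$ acts freely on the underlying space of $P$. This does not change $N$. Then $T_\C\cdot P$ is a locally trivial holomorphic principal bundle over the complex space $N$, and we let $D$ be its pullback to $S$. Its degrees are lattice vectors $v_i=\frac1{2\pi}\int_{\Sigma_i}d\theta$, which vanish for the contracted curves. By~\eqref{level},
\begin{equation}\label{area}
\int_{\Sigma_i}\omega=2\pi\xi(v_i).
\end{equation}
So $\kappa=\sum\xi(v_i)\varpi_i$ has nonnegative coefficients, which vanish precisely for the contracted curves.

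By (K3), we may identify $N^\circ$ with $M^\circ_{(\kappa,0,0)}$, preserving $I_1$, $\Omega$ and $Y$. Let $\omega'$ be Kronheimer's K\"ahler form. Define $\rho\colon K\to T$ by the $v_i$, and let $(P',\theta')$ be the associated $T$-bundle with connection over $N^\circ$.

\begin{prop}\label{torelli}
We have $\omega=\omega'$ and $(P^\circ,\theta)\cong(P',\theta')$. The function $f$ differs by a bounded amount from the function $f'=|p|^2/2$ on $M^\circ_{(\kappa,0,0)}$. The $v_i$ and $u_j$ together span $\ft$.
\end{prop}

\begin{proof}
We first compare $f$ with $f'$. By Kempf--Ness, $f'\geq f_\infty$. By \eqref{level} and~\eqref{decay}, $Yf'=2f'+O(r^{-2})$, so $e^{-2t}f'\circ\gamma_t$ converges on $N_\infty$. If $p_t\in\M$ represents $\gamma_t(y)$ at the level $(\kappa,0,0)$, then any limit point of $e^{-t}p_t$ lies in $\mu_K^{-1}(0)$ and represents the image of $y$ in $M_0$. So the limit is $f_\infty$. From \eqref{finf}, its analogue for $f'$, and~\eqref{limit}, we obtain
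\[
f-f'=\text{const}+O(1/r),\qquad Y(f-f')=O(1/r).
\]
Moreover $f'$ is locally bounded on $N$ by Lemma~\ref{bounded}, and $e^{-2t}\gamma_t^*\omega'\to\omega_\infty$ on $N_\infty$ as in~\eqref{blow}.

Next we compare the bundles. By (K2), $D$ is isomorphic to $D'=\cS\times_\rho T_\C$. Both carry lifts of the $\C^*$-action on $S$, generated by the Euler fields $E$ and $E'$ of $C$ and $\M$. We can choose the isomorphism so that the lifts differ by a homomorphism $\C^*\to T_\C$. To see this, it suffices to find a nowhere zero weight vector among the sections of a $\C^*$-equivariant line bundle on $S$ which is holomorphically trivial. The sections over the compact connected curve $\bigcup\Sigma_i$ form a line, on which the circle acts with some weight. Take the component of that weight of any trivializing section. Its zero set is closed, $\C^*$-invariant and disjoint from $\bigcup\Sigma_i$, hence empty.

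With $\sigma$ as in \S\ref{vary}, we now have $P^\circ=\{\sigma=0\}$ and $P'=\{\sigma=h\}$ for some $h\colon N^\circ\to\ft$, and $\theta'=\theta-d^ch$. Lemma~\ref{bounded} shows that $h$ is locally bounded on $N$, because $v_i=0$ whenever $\kappa_i=0$. The first equation of~\eqref{level} gives $E\sigma=2\Phi\xi$ and $E'(\sigma-h)=2\rho_*(\Phi_K\kappa)$. Since $E-E'$ is a constant vertical field, $Yh=\text{const}+O(1/r)$ by \eqref{limit} and~\eqref{decay}.

We claim that if $\psi$ is as in Lemma~\ref{max}, with $\hat\omega=\omega+\omega'$, and $Y\psi=c+O(1/r)$ for a constant $c$, then $\psi$ is constant. Indeed, $\psi_t=\psi\circ\gamma_t-ct$ converges locally uniformly on $N_\infty$, to a function $\psi_\infty=c\log|z|+\beta$, where $\beta$ is a function on the link. For any test function $\chi$ on $N_\infty$,
\[
\int\psi_t\,dd^c\chi\wedge e^{-2t}\gamma_t^*\hat\omega=0.
\]
The positive forms $e^{-2t}\gamma_t^*\hat\omega$ converge weakly as measures to $2\omega_\infty$, so $\psi_\infty$ is harmonic on the flat cone. This says that $2c+\Delta\beta=0$ on the link, whence $c=0$ and $\beta$ is constant. So $\psi$ has a limit at infinity, and the claim follows from Lemma~\ref{max}.

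By~\eqref{level}, $\omega-\omega'=dd^c\psi$ with $\psi=\frac12(f-f')+\xi(h)$, and both forms have square $\frac12\Omega\wedge\bar\Omega$. The claim gives $\omega=\omega'$. Then $\omega\wedge dd^ch=\omega\wedge(d\theta-d\theta')=0$, so the claim applies to the components of $h$. Thus $h$ is constant and $\theta'=\theta$.

Finally, suppose that some nonzero $\eta\in\ft^*$, which we may take to be small, annihilates all the $v_i$ and $u_j$. Then $\eta(d\theta)=\eta(d\theta')=0$, so~\eqref{var} gives $\omega-\omega^\eta=dd^c\ell^\eta$, and the two forms have the same square. The function $\ell^\eta$ is positive and bounded, and tends to zero at infinity by~\eqref{limit}. This contradicts Lemma~\ref{max}.
\end{proof}

\section{Extension to all levels}

Let $C'$ be the model cone for the data just found. A \emph{matching} at $x\in B$ is a $T$-equivariant diffeomorphism $P_x^\circ\to P_x'^\circ$ which preserves $\theta$ and the three forms $\omega_a$, and changes $r$ by a bounded amount. Proposition~\ref{torelli} provides a matching at $x_0$ which also preserves $Y$.

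\begin{prop}\label{spread}
This matching extends to an isomorphism $\Psi\colon C_B^\circ\to C_B'^\circ$ of hyperk\"ahler manifolds, which preserves $\mu$ and $r$ and commutes with $\HQ^*\times T$.
\end{prop}

\begin{proof}
Take a matching at any $x\in B$, and transport it to $x+\eta\otimes e_a$ by the flows of $H_{a,\eta}$ and $H'_{a,\eta}$. By~\eqref{var}, the forms $\omega_a^\eta$ and $\omega_a'^\eta$ have the same square and differ by $dd^c_a(\ell'^\eta-\ell^\eta)$. The function $\ell'^\eta-\ell^\eta$ is bounded and tends to zero at infinity, since $\Phi$ and $\Phi'$ are bounded and both satisfy~\eqref{limit}. By Lemma~\ref{max} it vanishes. Using~\eqref{var} again, we conclude:
\begin{itemize}
\item[$(*)$] every matching preserves $\Phi$, and the flows carry matchings to matchings.
\end{itemize}

Let $U=U_1\times U_2\times U_3$ be a product of convex open subsets of $\ft^*$ which contains $x$ and is relatively compact in $B$. Transport the matching in the directions $a=1,2,3$, in that order. This gives a diffeomorphism $\Psi$ over $U$ which is a matching on each level. Let $L\colon T_pC\to T_{\Psi(p)}C'$ be the linear map which agrees with $d\Psi$ on vectors tangent to the level, and sends $I_a\ul v$ to $I_a'\ul v$. By $(*)$, $L$ is a quaternion linear isometry and $d\Phi'\circ L=d\Phi$. We must show that $d\Psi=L$.

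For commuting triholomorphic Killing fields, $\nabla_{\ul v}\ul w=\nabla_{\ul w}\ul v=-\frac12\nabla g(\ul v,\ul w)$, and so
\[
[I_a\ul v,I_b\ul w]=\textstyle\sum_c\varepsilon_{abc}\,I_c\nabla g(\ul v,\ul w).
\]
Hence the bracket of $H_a=H_{a,\eta}$ and $H_b=H_{b,\eta'}$ is given by a universal expression in the metric, the complex structures, the Killing fields, $\Phi$ and $d\Phi$. It follows that $L[H_a,H_b]=[H_a',H_b']$. These brackets are tangent to the levels, since the fields lift constant fields on $B$. Therefore $\Psi^*[H_a',H_b']=[H_a,H_b]$.

Put $W_a=\Psi^*H_a'-H_a$. For fixed $a$ the flows commute, so by construction $W_3=0$ everywhere, $W_2=0$ where $\mu_3=x_3$, and $W_1=0$ where $(\mu_2,\mu_3)=(x_2,x_3)$. The bracket identity gives $[H_3,W_2]=[H_3,W_1]=0$, so $W_2=0$ everywhere. It then gives $[H_2,W_1]=0$, so $W_1=0$ everywhere. Thus $d\Psi=L$.

A matching at any point of $U$ therefore extends to an equivariant hyperk\"ahler isomorphism over $U$ preserving $\mu$. The extension is unique, since it must commute with the flows. So the matchings form a covering space of $B$, and as $B$ is simply connected, the matching at $x_0$ extends over all of $B$.

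The field $E-\Psi^*E'$ is parallel. It vanishes on $P^\circ_{x_0}$ by~\eqref{level}, and hence everywhere. So $\Psi$ preserves $E$, the $I_aE$ and $r=|E|$.
\end{proof}

\begin{prop}\label{complete}
The map $\Psi$ extends to an equivariant homeomorphism $C\to C'\smallsetminus\{0\}$, which is an isometry over the part where $G$ acts locally freely.
\end{prop}

\begin{proof}
Give $C'$ the complete metric defined by the distance between $G$-orbits in $\M\oplus\HQ^k$. Since $C\smallsetminus C_B^\circ$ has codimension at least three, $\Psi$ is $1$-Lipschitz for the distance on $C$, and so it extends to $C$. The extension is equivariant and preserves $r$. Hence it is proper, and it is surjective by Lemma~\ref{model}.

The $G_\C$-invariant polynomials separate the points of $C'$. Their pullbacks are locally Lipschitz, and holomorphic almost everywhere, hence holomorphic. So the fibres of $\Psi$ are compact analytic subsets of $C$. They are finite, because $f$ is strictly plurisubharmonic.

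We next show that the induced map from $C/T$ to
\[
\cM=C'/T=\{(x,y):y\in M_{\lambda x}\}
\]
is injective. It is proper with finite fibres, and it restricts to a homeomorphism from the dense set $C_B^\circ/T$ onto $\cM_B^\circ=C_B'^\circ/T$. If $(x,y)$ had two preimages, it would have a neighbourhood $W$ such that $W\cap\cM_B^\circ$ is the disjoint union of two open sets, each accumulating at $(x,y)$.

To exclude this, note that $y$ has arbitrarily small connected punctured neighbourhoods in $M_{\lambda x}$, by (K1). So we can choose a compact neighbourhood $W_0\subset W$ of $(x,y)$ whose boundary meets $M_{\lambda x}$ inside a connected open set $O$, relatively compact in $W\cap M^\circ_{\lambda x}$. The projection $\cM\to\ft^*\otimes\R^3$ is a submersion along $\overline O$. Hence, over a small ball $U$ about $x$, the boundary of $W_0$ lies in a product neighbourhood $O\times U\subset W$ consisting of free orbits. For $x'\in U\cap B$, the manifold $M^\circ_{\lambda x'}$ is connected and unbounded. Each of its points in $W_0$ can therefore be joined, within $W_0\cap M^\circ_{\lambda x'}$, to the connected set $O\times(U\cap B)$. So all points of $\cM_B^\circ$ near $(x,y)$ lie in one component of $W\cap\cM_B^\circ$, as required.

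Each fibre of $\Psi$ thus lies in a single $T$-orbit, and the stabilizer of the image point acts transitively on it. This stabilizer is connected and the fibre is finite, so the fibre is a point. Hence $\Psi$ is a homeomorphism.

Where $G$ acts locally freely, $C'$ is a hyperk\"ahler orbifold, in which the complement of $C_B'^\circ$ has codimension at least three, as in \S\ref{setup}. So $\Psi^{-1}$ is locally $1$-Lipschitz there, as is $\Psi$, for the Riemannian distances. Thus $\Psi$ is an isometry over this part.
\end{proof}

\section{Singular points of the four-dimensional quotients}

\begin{prop}\label{orb}
Let $n=1$, and let $v_1,\dots,v_m,u$ be nonnegative integers, not all zero. Then $Q=Q(\Gamma,v,u)$ is a compact SDE orbifold of positive scalar curvature.
\end{prop}

\begin{proof}
By (K1), $G$ acts locally freely at the nonzero points where $\mu'=0$. The rest of $Q$ is $P'_{x_0}/S^1$, where $x_0=(\xi,0,0)$ with $\xi>0$, and $S^1$ is generated by $I_1E$. By~\cite{GL}, it remains to examine the points over the finitely many singular points of $N'_{x_0}$. We drop the primes.

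Let $\B\subset\C^2$ be a holomorphic uniformizing ball about such a point, as given by (K3). The bundle $\cS\times_\rho T_\C$ has degree zero on the contracted curves, so it is holomorphically trivial near them. This identifies the pullback of $P_{x_0}$ to $\B\smallsetminus\{0\}$ with $(\B\smallsetminus\{0\})\times T$. If $\varphi$ is the angle on $T$, then by~\eqref{level}
\[
\theta=d\varphi-d^ch,\qquad\omega_1=dd^c(\tfrac12f-\xi h),
\]
where $h$ and $f$ are bounded, by Lemma~\ref{bounded}.

The form $\Omega$ extends to $\B$ without zeros. On a ball, the complex Monge--Amp\`ere equation with smooth positive right-hand side and smooth boundary values has a smooth strictly plurisubharmonic solution~\cite{CKNS}. After shrinking $\B$, we may therefore solve $(dd^c\phi)^2=\frac12\Omega\wedge\bar\Omega$ with $\phi=\frac12f-\xi h$ on $\partial\B$. By Lemma~\ref{max}, the two functions agree on $\B\smallsetminus\{0\}$. So the hyperk\"ahler metric $g_N$ extends smoothly to $\B$.

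The function $h$ is bounded and harmonic, so it extends smoothly, and hence so does $\theta$. The holomorphic field $Y$ extends, and it vanishes at $0$ because it is invariant under the local group. Since $df=g_N(Y,\cdot)$, the function $f$ extends smoothly. We have $f(0)>0$ because the level $x_0$ is bounded away from the vertex. By~\eqref{level}, $\Phi=(2f-|Y|^2)/4\xi^2$ is smooth and positive near $0$.

The metric of $Q$ is $1/2f$ times the metric of the cone on the orthogonal complement of $\HQ E$. By~\eqref{level}, its pullback to $P_{x_0}$ is
\[
\frac1{2f}\Bigl(g_N+\frac{\theta^2}{\Phi}\Bigr)-\frac1{4f^2}\Bigl(df^2+(\iota_Y\omega_1+2\xi\theta)^2+(\iota_Y\omega_2)^2+(\iota_Y\omega_3)^2\Bigr).
\]
This tensor is smooth on $\B\times T$ and equals $g_N/2f$ along $\{0\}\times T$. The field $I_1E=I_1Y+2\ul{\Phi\xi}$ is also smooth, and along $\{0\}\times T$ it is nonzero and tangent to $T$. So $\B\times\{1\}$ gives, near its centre, a uniformizing chart for $Q$ in which the metric is smooth and positive definite. The SDE equations hold at the centre by continuity.
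\end{proof}

\end{document}
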